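\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title[Non-computability of the Axiom A locus]{Non-computability of the Axiom A Locus for Polynomial Skew Products of $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Boyd and Wolf proved that the Axiom A locus of polynomial skew products of $\C^2$ of a fixed degree is lower semi-computable: an algorithm exhausts it from the inside, without an error estimate. We show that no error estimate is possible. In every sufficiently large degree, the closure of the Axiom A locus is not computable, and it is undecidable whether a rational box of parameters contains an Axiom A map. The same holds for the stability locus. These statements concern the full parameter space and involve no specially chosen constants. The proof embeds Hilbert's tenth problem in the unfolding of finitely many heteroclinic connections.
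\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Can a computer draw the parameter space of a family of holomorphic maps with guaranteed accuracy? For the Mandelbrot set the question goes back to Penrose \cite{Pen}, and Hertling \cite{Her} showed that density of hyperbolicity implies a positive answer. In one variable, stable maps are dense in every holomorphic family \cite{MSS}. Individual Julia sets can be non-computable \cite{BY}, and Coronel, Rojas and Yampolsky \cite{CRY} transferred this phenomenon to the bifurcation locus of the cubic family $\lambda z+bz^2+z^3$, $b\in\C$. There the non-computability is built into a specially constructed indifferent multiplier $\lambda$.

In two variables stability is no longer dense \cite{BT,Duj,Taf}, even among polynomial skew products. Parameter space contains open regions of hyperbolic maps and open regions without any. A first task for a picture is to tell these apart.

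Boyd and Wolf \cite{BW} began the study of computability in this setting. They showed that the non-wandering set of an Axiom A skew product is computable, and that the Axiom A locus is the union of a computable list of balls. Their algorithm never indicates whether a region that is still blank will remain blank. We prove that no algorithm can supply this information.

\subsection{Statement of the Results}

Let $\sP_d$ be the space of maps $f(z,w)=(p(z),q(z,w))$, where $p$ and $q$ are polynomials of degree $d\geq2$ and the coefficient of $w^d$ in $q$ is non-zero. It is an open subset of the space of coefficients. Let $\sA_d\subset\sP_d$ be the Axiom A locus, and let $\sS_d\supset\sA_d$ be the stability locus in the sense of Berteloot, Bianchi and Dupont \cite{BBD}.

\begin{thm}\label{thm:main}
There is $d_0$ such that, for every $d\geq d_0$, the closures of $\sA_d$ and of $\sS_d$ are not computable. They are not even upper semi-computable. The same holds in the normalized parameter space used in \cite{BW}.
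\end{thm}

\begin{cor}\label{cor:box}
Fix $d\geq d_0$. No algorithm decides whether an open rational box of parameters contains an Axiom A map. If ZFC is consistent, then some rational box contains no Axiom A map although this cannot be proved in ZFC.
\end{cor}

Theorem \ref{thm:main} also says that the interior of the bifurcation locus is not lower semi-computable. Hence no system of finitely checkable certificates, based on blenders or on anything else, accounts for all robust bifurcations.

We deduce these results from the following theorem, which shows that every recursively enumerable set can be read off from the closure of the Axiom A locus.

\begin{thm}\label{thm:universal}
Let $\Sigma$ be a recursively enumerable set of positive integers. For every sufficiently large $d$ there are a closed rational box $B\subset\sP_d$ and computable functions $x,\tau:B\to\C$ such that, for all sufficiently large $j$, the following are equivalent:
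\begin{enumerate}
\item $j\in\Sigma$;
\item some $f\in B$ with $x(f)=1$ and $\tau(f)=1/j$ lies in $\overline{\sA_d}$;
\item some $f\in B$ with $x(f)=1$ and $\tau(f)=1/j$ lies in $\overline{\sS_d}$.
\end{enumerate}
\end{thm}

The main difficulty is that all perturbations of $f$ are allowed, so the dynamics itself must enforce every relation we need. The maps in $B$ have a saddle fixed point with vertical multiplier $\nu\approx\frac12$ and a repelling fixed point with vertical multiplier $\mu\approx2$. We put $x=\mu\nu=e^\eta$. Near the saddle, the postcritical set forms a self-similar pattern, the \emph{key}. Near the repelling point, the Julia set forms another one, the \emph{lock}. Heteroclinic orbits insert copies of the key into the lock, and $f$ is Axiom A when no copy touches the lock.

We arrange that a key fits only if its center misses the center of the lock by about $\mu^{-n}$, where $n$ is an integer comparable to $1/|\eta|$. Hyperbolicity thus forces equations up to exponentially small errors, and it produces integers. The key carries smaller keys and the lock carries smaller locks. Nesting them three times turns these constraints into a Diophantine equation.

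Several ingredients are borrowed. Blenders are due to Bonatti and D\'iaz \cite{BD}, and were used to produce robust bifurcations by Dujardin \cite{Duj}. Comparing the multipliers at the two ends of a heteroclinic orbit goes back to Palis \cite{Pal}. Our encoding of polynomial equations by point configurations is in the spirit of von Staudt and Mn\"ev \cite{Mn}. Recovering an integer $j$ from $(x^j-1)/(x-1)$ is a version of a device of Denef \cite{Den}. Confining the dynamics by a high power is familiar from \cite{Lin}. For undecidability results of other kinds, see \cite{AM} (in the Blum--Shub--Smale model), \cite{JK} (self-affine sets) and \cite{Kor} (Lyapunov stability of equilibria).

Section \ref{sec:prelim} contains background material. Section \ref{sec:design} translates a Diophantine equation into an incidence problem, and Section \ref{sec:model} realizes this problem by skew products. Section \ref{sec:hyp} determines when these maps are limits of Axiom A maps. The results above are proved in Section \ref{sec:proofs}.

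\section{Background/Preliminaries}\label{sec:prelim}

\subsection{Computability}\label{sec:comp}

An open subset of $\C^N$ is \emph{lower semi-computable} if it is the union of a computable sequence of open rational boxes. A closed set is \emph{upper semi-computable} if its complement is lower semi-computable. It is \emph{computable} if its distance function is computable. For compact sets this is equivalent to effective approximation in the Hausdorff metric. Computable closed sets are upper semi-computable.

We use two standard facts. First, upper semi-computability is preserved, uniformly, under intersections and under preimages by computable maps defined on a closed rational box. Second, emptiness of an upper semi-computable subset of such a box is semi-decidable, since one can search for a finite cover of the box by pieces of the complement.

\begin{thm}[Davis--Putnam--Robinson--Matiyasevich \cite{Mat}]\label{thm:DPRM}
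For every recursively enumerable set $\Sigma$ of positive integers there is a non-constant $P\in\Z[j_1,\dots,j_m]$ such that a positive integer $j$ lies in $\Sigma$ if and only if $P$ has an integer zero with $j_1=j$.
\end{thm}

\subsection{Polynomial skew products of $\C^2$}

Let $J_p$ be the Julia set of $p$, and write $f^n(z,w)=(p^n(z),Q^n_z(w))$. For $z\in J_p$, let $K_z$ be the set of $w$ with bounded orbit, and let $J_z=\partial K_z$. Then $w\in J_z$ if and only if $q(z,w)\in J_{p(z)}$. The Julia set $J_2$ of $f$ is the closure of $\bigcup_{z\in J_p}\{z\}\times J_z$. The map is \emph{vertically expanding} if there are $c>0$ and $\lambda>1$ with $|(Q^n_z)'(w)|\geq c\lambda^n$ for all $z\in J_p$, $w\in J_z$ and $n\geq1$. By the \emph{postcritical set} we mean the union of the forward images of $\{(z,w):z\in J_p,\ \partial_wq(z,w)=0\}$.

Let $G=\lim d^{-n}\log^+\|f^n\|$, and let $L(f)$ be the sum of the Lyapunov exponents of the measure of maximal entropy. The function $G$ is continuous and plurisubharmonic jointly in the point and the map.

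\begin{thm}[Jonsson \cite{Jon}]\label{thm:J}
The set $\sA_d$ is open. Moreover:
\begin{enumerate}
\item If all critical points of $p$ escape, then $f$ is Axiom A if and only if it is vertically expanding.
\item The map $f$ is vertically expanding if and only if the closure of the postcritical set is disjoint from $J_2$.
\item Let $m_p$ be the equilibrium measure of $J_p$. Up to a constant depending only on $p$ and the coefficient of $w^d$,
\[
L(f)=\int\sum_{w:\ \partial_wq(z,w)=0}G(z,w)\,dm_p(z).
\]
\end{enumerate}
\end{thm}

A map is \emph{stable} if $L$ is pluriharmonic near it. By \cite{BBD}, this is equivalent to the holomorphic motion of the repelling cycles in $J_2$. Axiom A skew products are stable; see \cite{AB,Jon}.

\section{Diophantine equations as incidence problems}\label{sec:design}

Fix $\Sigma$ and $P$ as in Theorem \ref{thm:DPRM}, and let $D=\deg P$. This section uses only affine geometry in $\C$.

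\subsection{Gadgets}\label{sec:gadgets}

We build a finite bipartite graph. Its vertices are \emph{key gadgets} and \emph{lock gadgets}. Each is a copy of a finite set of rationals, except for one \emph{anchored} gadget of each kind, which is a copy of $2^\Z$. An edge $e$, called a \emph{link}, joins a key gadget $I$ to a lock gadget $J$ and carries a rational affine bijection $V_e$. Its \emph{overlap} is $I\cap V_e^{-1}(J)$.

A \emph{deformation} moves the points of each finite gadget slightly. It replaces the points $2^{-k}$ of the anchored key gadget by $\nu^k$, and the points $2^{-l}$ of the anchored lock gadget by $\mu^{-l}$, where $\nu\approx\frac12$ and $\mu\approx2$. We write $x=\mu\nu=e^\eta$ with $\eta$ small. A deformation \emph{respects} a link if some affine map sends the deformed overlap to the corresponding deformed points of $J$.

The \emph{shape} of a triple $(y_0,y_1,y_2)$ is $(y_2-y_1)/(y_1-y_0)$. To \emph{attach} an ordered triple in a key gadget to a three-point lock gadget of the same shape is to add the link sending one to the other. This link is respected exactly when the two deformed shapes agree. A \emph{register} is a lock gadget $\{0,1,2\}$, and its \emph{value} is its deformed shape, a number near $1$. We use five kinds of gates.

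\smallskip
\emph{Copy.} Attach a key gadget $\{0,1,2\}$ to two registers. Their values must agree.

\emph{Unit.} Attach both $(0,1,2)$ and $(2,1,0)$ in a key gadget $\{0,1,2\}$ to one register. Its value satisfies $y=1/y$, so $y=1$.

\emph{Arithmetic.} In a key gadget $\{0,1,2,3,4\}$, attach $(0,1,2)$, $(1,2,3)$, $(2,3,4)$ and $(0,2,4)$ to four distinct registers. The constraint on their values is
\begin{equation}\label{eq:gate}
y_4(1+y_1)=y_1y_2(1+y_3).
\end{equation}

\emph{Clock.} Attach $(\frac14,\frac12,1)$ in the anchored key gadget to a lock gadget $\{0,1,3\}$, whose shape becomes $1/\nu$. Link a key gadget $\{0,1,3\}$ to the anchored lock gadget by $y\mapsto(y+1)/4$, and attach it to a second lock gadget $\{0,1,3\}$, whose shape becomes $\mu$. In a key gadget $\{-2,-1,0,1,2\}$, attach $(1,0,-2)$ and $(-1,0,2)$ to these two lock gadgets, respectively. Attach $(-2,0,2)$ to a register of value $1$, and $(-1,0,1)$ to a new register. If the deformed points are $y_i$, with $y_0=0$, then $y_1=-\nu y_{-2}=\nu y_2=-\mu\nu y_{-1}$. So the new register has value $x$.

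\emph{Counter.} Attach a key gadget $\{-1,0,1\}$ to a new register. Also link it to a new lock gadget $\{0,1\}$ by both maps $y\mapsto\pm y$, and call the point $0$ of this lock gadget \emph{marked}. If the register has value $y$, the slope of the affine map respecting the minus link is $-y$ times the slope for the plus link.

\smallskip
With copies and units, \eqref{eq:gate} produces from $y$ and $y'$ new registers with values $yy'$, $y/y'$, $(1+y)/2$ and $2y-1$. It therefore produces $1+y-y'=y'\bigl(2\cdot\frac{1+y}{2y'}-1\bigr)$. Thus from $1+\xi$ and $1+\xi'$ we obtain $1+\xi-\xi'$, then $1+\xi+\xi'$, and then $1+\xi\xi'$. Consequently, for any integer polynomial $Q$ without constant term, finitely many gates produce a register of value $1+Q$. Each gate determines one new register from earlier ones.

We start with the clock, of value $1+\xi_0$, with $m$ counters, of values $1+\xi_1,\dots,1+\xi_m$, and with free registers of values $1+\zeta_0,\dots,1+\zeta_m,1+\tau$. The plus and minus links of the $i$-th counter are denoted by $e_i^\pm$. We impose the equations
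\begin{equation}\label{eq:system}
\begin{gathered}
\xi_i^{D+2}=\xi_0^{D+1}\zeta_i\quad(1\leq i\leq m),\qquad \tau\xi_1=\xi_0,\\
\bigl(\xi_0^DP(\xi_1/\xi_0,\dots,\xi_m/\xi_0)\bigr)^2=\xi_0^{2D+1}\zeta_0 .
\end{gathered}
\end{equation}
To impose an equation $Q=0$, we produce $1+Q$ and apply a \emph{final} unit gate to it.

All links so far have \emph{level} $2$. We add one more key gadget $\{0,1\}$ and one more lock gadget $\{0,1\}$, joined by two links $e^+:y\mapsto y$ and $e^-:y\mapsto1-y$ of \emph{level} $1$.

\subsection{The design}

Place each gadget $I$ in $\C$ by a map $\Pi_I(y)=\rho_Iy+\rho_I'$. Take $\rho'_I=0$ if $I$ is anchored. Take all other coefficients, together with two further numbers $\ep_*$ and $\Phi_*$, algebraically independent. Let $\F$ be the field they generate.

The images of the points of the key gadgets are the \emph{teeth} $a_t$, and those of the lock gadgets are the \emph{slots} $b_s$. An anchored gadget contributes only the image of $1$. A link $e$ gives an \emph{entry} of the same level, namely the affine map
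\[
S_e=\Pi_J\circ V_e\circ\Pi_I^{-1},\qquad S_e(y)=\ep_e+\Phi_ey .
\]
Put $u_t=\rho_I$ for a tooth of $I$. For a slot of $J$, put $v_s=\rho_J/\Phi_{e^+}$ if it is marked and $v_s=\rho_J/\Phi_*$ otherwise.

An \emph{incidence} of an entry $e$ is a tuple $\iota=(e,t,k,s,l)$, with $k,l\in\Z$, such that
\[
2^lS_e(2^{-k}a_t)=b_s .
\]
For a link, this says that $V_e\Pi_I^{-1}(2^{-k}a_t)=\Pi_J^{-1}(2^{-l}b_s)$. The two sides involve disjoint sets of independent numbers, so both are rational. Hence the incidences correspond exactly to the points of the overlap, with $k=0$ unless $I$ is anchored and $l=0$ unless $J$ is anchored.

Each incidence has a \emph{child} entry $e(\iota)$, which satisfies
\begin{equation}\label{eq:child}
\Phi_{e(\iota)}=2^{l-k}\Phi_eu_t/v_s .
\end{equation}
The child of the marked incidence of $e_i^\pm$ is $e^\pm$. For an unmarked incidence, the right side of \eqref{eq:child} is a rational multiple of $\Phi_*$. Its child is a new entry of \emph{level} $0$, with this slope and with $\ep_{e(\iota)}=\ep_*$. Entries of level $0$ have no incidences, by the independence of $\ep_*$. We call all these data the \emph{design}.

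\begin{lem}\label{lem:generic}
For all entries $e,e'$, teeth $a_t$ and slots $b_s$:
\begin{enumerate}
\item $S_e$ does not vanish on $\{0\}\cup2^\Z a_t$;
\item neither $\ep_e$ nor $\Phi_ea_t$ lies in $2^\Z b_s$;
\item if $\Phi_e/\Phi_{e'}\in2^\Z$, then $\ep_e=\ep_{e'}$.
\end{enumerate}
\end{lem}

\begin{proof}
Whenever an entry of level $0$ is involved, the claims follow from the choice of $\ep_*$ and $\Phi_*$. Consider a link from $I$ to $J$. No link joins the two anchored gadgets. Also $V_e(0)\notin J$ if $I$ is anchored, and $0\notin V_e(I)$ if $J$ is anchored. Separating variables as above gives (1) and $\ep_e\notin2^\Z b_s$. If $\Phi_ea_t\in2^\Z b_s$, then $\rho_Ja_t$ is a rational multiple of $\rho_Ib_s$, which forces both $I$ and $J$ to be anchored. Finally, if $\Phi_e/\Phi_{e'}$ is rational, then $e$ and $e'$ join the same gadgets. Distinct links with this property have slopes of opposite signs.
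\end{proof}

\subsection{Approximate solutions}

A \emph{configuration} consists of numbers $\nu,\mu$, of points $\hat a_t,\hat b_s$ for the gadgets joined by links of level $2$, and of affine maps $\hat S_e$ for these links. The design is a configuration, with $\nu=\frac12$ and $\mu=2$. A configuration near the design determines a deformation, and in particular numbers $x=e^\eta$ and $\tau$. Given integers $j_1,\dots,j_m$, its \emph{defects} are
\[
o_\iota=\mu^l\hat S_e(\nu^k\hat a_t)-\hat b_s,\qquad
o_i=\hat S'_{e_i^-}/\hat S'_{e_i^+}+x^{j_i},
\]
where $\iota$ runs over the incidences of the entries of level $2$, and $1\leq i\leq m$. As $\eta\to0$, we call a quantity \emph{negligible} if it is $O(e^{-c/|\eta|})$ for some $c>0$.

\begin{prop}\label{prop:design}
{\rm(a)} Consider a sequence of configurations in a small fixed neighborhood of the design, with $0\neq\eta\to0$ and $\tau\to1/j$, where $j$ is a positive integer. Suppose the defects are negligible for some integers $j_i$, varying along the sequence, with $|j_i\eta|\leq1$. Then $j\in\Sigma$.

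{\rm(b)} There is a continuous family of configurations $\mathbf c(\tau)$ with $x=1$, indexed by their value of $\tau$ near $0$, such that $\mathbf c(0)$ is the design and the following holds. Suppose $P(j_1,\dots,j_m)=0$ and $j=j_1$ is sufficiently large. Prescribe any negligible defects, as functions of $\eta>0$. Then for small $\eta$ there is a configuration with $\nu=\frac12$, $\mu=2e^\eta$ and exactly these defects, and it tends to $\mathbf c(1/j)$ as $\eta\to0$.
\end{prop}

\begin{proof}
(a) Up to negligible errors, the gates work as described, $\xi_0=x-1$, $\xi_i=x^{j_i}-1$, and \eqref{eq:system} holds. The $\zeta_i$ are bounded and $|x^{j_i}-1|\asymp|j_i\eta|$. The first equations therefore give $|j_i|^{D+2}=O(1/|\eta|)$. Since $\xi_i/\xi_0=j_i+O((1+j_i^2)|\eta|)$, it follows that
\[
P(\xi_1/\xi_0,\dots,\xi_m/\xi_0)=P(j_1,\dots,j_m)+o(1).
\]
By the last equation the left side tends to $0$. So the integer $P(j_1,\dots,j_m)$ is eventually $0$. The remaining equation gives $\tau j_1\to1$, so eventually $j_1=j$.

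(b) Fix at their design positions two points of each finite gadget, the anchored tooth and the anchored slot. Set aside the final gates. Regard $\eta$, $\zeta_i$, $\tau$, the vector $o$ of defects and the numbers $\xi_i:=x^{j_i}-1$ as independent inputs. When $o=0$, going through the gates in order determines all remaining points and all maps $\hat S_e$. At each step the derivative of the equation with respect to the new unknown is non-zero at the design. By the implicit function theorem there is a solution depending holomorphically on all small inputs.

The final gates add only the equations \eqref{eq:system}, with errors $O(|o|)$ that depend holomorphically on the inputs. They hold if all inputs except $\tau$ vanish, and this defines $\mathbf c(\tau)$. Now substitute $\xi_0=e^\eta-1$, $\xi_i=e^{j_i\eta}-1$ and the prescribed defects. Then $P(\xi_1/\xi_0,\dots,\xi_m/\xi_0)=O(\eta)$, and the equations take the form
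\[
\zeta_i=O(\eta)\quad(0\leq i\leq m),\qquad \tau=1/j+O(\eta),
\]
with right sides continuous in $(\zeta,\tau)$. Brouwer's theorem provides a solution.
\end{proof}

\section{Realizing the design by skew products}\label{sec:model}

\subsection{The pattern of the lock}

The map $X\mapsto X/2+X^2$ has critical value $-1/16$, and its Koenigs coordinate $\phi_1$ at $0$ is univalent on $|X|<1/4$. Choose $g\notin\F$ so large that the function $g\phi_1/\phi_1(-1/16)$ takes each value $a_t$ at a point $X_t$ with $|X_t|<1/20$. We call $g$ and the $a_t$ \emph{labels}.

Let $Z$ be the closure of the set of points $2^lS_e(2^{-k}a)$, where $e$ is an entry, $a$ is a label and $k,l\in\Z$. By Lemma \ref{lem:generic}(1) and since $g\notin\F$, there is $c>0$ with
\begin{equation}\label{eq:lower}
|S_e(2^{-k}a)|\geq c\max(1,|2^{-k}a|).
\end{equation}
So a limit of such points along distinct pairs $(k,l)$ lies in $\{0\}\cup2^\Z\ep_e\cup2^\Z\Phi_ea$. Thus $Z$ is countable, $2Z=Z$, and $Z\subset\F+\F g$.

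The points $S_e(g)$ and $S_e(g/2)$ are the \emph{guide points}. They are not limits of the above kind, and by Lemma \ref{lem:generic}(2) neither are the slots. Fix $0<\vartheta<\frac1{10}$ such that each guide point and each slot is at distance more than $10\vartheta$ from the other points of $Z$.

\begin{lem}\label{lem:rigid}
There is $N\geq20$ with the following property for every entry $e$. Let $S(y)=\ep+\Phi y$ satisfy
\[
\tfrac23\leq|\ep/\ep_e|\leq\tfrac32,\qquad|\Phi/\Phi_e-1|\leq\tfrac1N,\qquad
\dist(S(2^kg),Z)\leq\tfrac1N\ \text{ for }|k|\leq N .
\]
Then $S(g)$ and $S(g/2)$ are within $\vartheta$ of $S_e(g)$ and $S_e(g/2)$.
\end{lem}

\begin{proof}
By compactness it suffices to show that if $\ep\neq0$ and $\ep+2^k\Phi_eg\in Z$ for all $k\in\Z$, then $\ep\in2^\Z\ep_e$. The coefficient of $g$ in a point of $Z$ lies in $\{0\}\cup\bigcup_{e'}2^\Z\Phi_{e'}$, a set which accumulates only at $0$. Letting $k\to-\infty$, we see that $\ep\in\F$. Hence $\ep+\Phi_eg=2^l\ep_{e'}+2^i\Phi_{e'}g$ for some $e',l,i$. Now compare coefficients and apply Lemma \ref{lem:generic}(3).
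\end{proof}

For each $e$ choose a circle $C_e$ disjoint from $Z$, with center $\Phi_eg$ and radius less than $|\Phi_eg|/(2N)$. Choose $r<\min(\vartheta,1/(4N))$ with $\dist(C_e,Z)>3r$ for all $e$. Choose $R_0$ so that the disc $|w|<R_0-1$ contains these circles, the slots, and all points $S(2^kg)$ allowed in Lemma \ref{lem:rigid}. Finally, choose $R_1>4R_0$, $R_2\in(R_1+4,\frac32R_1)$ and $w_K$ with
\[
Z\cap\{R_1-1\leq|w|\leq R_2+1\}=\emptyset,\quad
\tfrac12R_2+1<|w_K|<R_1-1,\quad\dist(w_K,Z)>1 .
\]
To find them, take a thin annulus and a suitable point that miss $Z$, and multiply by a large power of $2$. Put $r'=r/(100R_2)$.

\subsection{The model}\label{sec:modelmaps}

We choose positive constants in the order
\[
\theta,\ \sigma,\ \kappa,\ 2^{-M},\ \delta_1,\ \delta,\ \delta_2,
\]
each sufficiently small in terms of everything before it. Here $M$ is an integer. The constants in Lemmas \ref{lem:linear} and \ref{lem:child} and in the estimates \eqref{eq:expansion}, \eqref{eq:renorm} will not depend on $\delta_1,\delta,\delta_2$. Put $\theta_i=10^i\theta$ for $i=0,1,2$. Put $\theta(s)=\theta_1$ if $s$ is marked, and $\theta(s)=\theta_0$ otherwise.

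Write $w=w_K+\kappa X$, $U=\{|X|<1/8\}$ and $\phi_0(w)=g\phi_1(X)/\phi_1(-1/16)$. Let $W$ be the union of the open discs of radius $\delta$ about the guide points and of radius $r$ about all other points of $Z$. Put
\[
E=\{|w|\leq R_0\}\setminus W .
\]
This set contains the disc of radius $r$ about a point $w_*$ of one of the circles $C_e$. The \emph{model} is the following finite family of polynomials $A_\omega$, indexed by \emph{symbols} $\omega$.

\smallskip
\emph{Key symbols.} There is a symbol $\alpha$ and one symbol for each tooth. In the coordinate $X$,
\[
A_\alpha(X)=X/2+X^2,\qquad A_t(X)=X_t+\sigma_tX+\frac{\sigma_t^2X^2}{4(X_t+1/16)},
\]
where $\sigma_t$ is determined by $(\phi_0\circ A_t\circ\phi_0^{-1})'(0)=\sigma u_t$. These maps send $\overline U$ into $\{|X|<1/10\}$ with derivative at most $3/4$. All have the critical value $X=-1/16$, where $\phi_0=g$.

\emph{Top symbols.} For each entry $e$ of level $2$, let $A_e(w)=2^Me^{-\theta_2}\Phi_e\phi_0'(w_K)(w-w_K)$.

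\emph{Lock symbols.} There is a symbol $\beta$ and one symbol for each slot:
\[
A_\beta(w)=2w,\qquad A_s(w)=\frac{w-b_s}{2^{-M}\sigma e^{\theta(s)}v_s}.
\]

\emph{Trap symbols.} These are the maps $w\mapsto w_*+\Lambda(w-w')$. Here $\Lambda$ is large in terms of $\delta$, and $w'$ runs over a finite $r/(4\Lambda)$-net in $E$.

\smallskip
By the choice of $\kappa$, $M$ and $\Lambda$, we have $|A_\omega(w)|>2R_2$ in each of these cases:
\begin{equation}\label{eq:out}
\begin{aligned}
&\omega\text{ is a key or top symbol and }|w-w_K|\geq\tfrac12;\\
&\omega=s\text{ and }|w-b_s|\geq r;\\
&\omega\text{ is a trap symbol and }\dist(w,E)\geq\delta/2.
\end{aligned}
\end{equation}

We also need finitely many functions on $U$, the \emph{model transitions}. For a top symbol $e$, the function $T^0=A_e$ has \emph{type} $e$. For an incidence $\iota=(e,t,k,s,l)$, the function
\[
T^0=A_s\bigl(2^lS_e(2^{-k}\phi_0\circ A_t)\bigr)
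=2^Me^{-\theta(s)}\Phi_{e(\iota)}\,\frac{\phi_0\circ A_t-a_t}{\sigma u_t}
\]
has type $e(\iota)$. Thus a model transition whose type $e$ has level $i$ equals $2^Me^{-\theta_i}\Phi_e$ times a function that is independent of $M$, univalent near $\overline U$ and tangent to $\phi_0$ at $w_K$. As $\theta$ is small and $M$ is large,
\begin{equation}\label{eq:T0}
|T^0(w)|\leq2R_2\ \Longrightarrow\ T^0(w)=2^M\Phi_e\phi_0(w)(1+\epsilon)\ \text{ with }|\epsilon|\leq r' .
\end{equation}

\subsection{Systems and their invariants}

Let $\Delta$ be the unit disc. Before choosing $\delta_2$, fix distinct points $z_\omega$ with $|z_\omega|<\frac12$, one for each symbol, and one more such point $z_0$. Let $\cH$ be the Banach space of bounded holomorphic functions on $\Delta$. We call its elements \emph{curves}, and put $\cK=\{\gamma:\|\gamma-w_K\|<\kappa/8\}$.

A \emph{system} is a family of holomorphic functions $\pi_\omega$ on $\Delta$ and $q_\omega$ on $\Delta\times\{|w|<R_1+1\}$ with
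\[
\sup|\pi_\omega-z_\omega|<\delta_2,\qquad\sup|q_\omega(z,w)-A_\omega(w)|<\delta_2 .
\]
The model is the system $(z_\omega,A_\omega)$. A system acts on curves of norm less than $R_1$ by
\[
(F_\omega\gamma)(z)=q_\omega\bigl(z,\gamma(\pi_\omega z)\bigr).
\]
By the Schwarz lemma, $F_\omega\gamma$ is uniformly as close as we wish to the constant $A_\omega(\gamma(z_\omega))$ if $\delta_2$ is small. For a key symbol $\omega$, the map $q_\omega(z,\cdot)$ has a single critical point in $|w|\leq R_1$. Its critical value is a curve $c_\omega\in\cK$.

\begin{lem}\label{lem:linear}
{\rm(a)} There are a fixed curve $\gamma_\alpha$ of $F_\alpha$, a number $\nu$, a curve $h$ and a holomorphic function $\phi:\cK\to\C$ such that $\phi\circ F_\alpha=\nu\phi$ and, uniformly on $\cK$,
\[
F_\alpha^k\gamma=\gamma_\alpha+\nu^k\phi(\gamma)h+O(3^{-k}).
\]

{\rm(b)} There are a number $\mu$, a holomorphic function $\chi$ on $\{\|\gamma\|<R_1\}$ and a holomorphic map $\psi:\{|y|<R_1/2\}\to\cH$ with the following properties. We have $\chi\circ F_\beta=\mu\chi$ wherever both sides are defined. If $|\mu^l\chi(\gamma)|<R_1/2$, then $F_\beta\gamma,\dots,F_\beta^l\gamma$ have norm less than $R_1$, and
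\[
F_\beta^l\gamma=\psi(\mu^l\chi(\gamma))+O(10^{-l}).
\]

These objects depend continuously on the system, and holomorphically on holomorphic parameters. For the model, $\nu=\frac12$, $\mu=2$, $\phi(\gamma)=\phi_0(\gamma(z_\alpha))$, $\chi(\gamma)=\gamma(z_\beta)$ and $\psi(y)=y$.
\end{lem}

\begin{proof}
(a) The map $F_\alpha$ contracts $\cK$ by the factor $0.8$, so it has a fixed curve $\gamma_\alpha$. Its derivative there is $\gamma\mapsto b\cdot\gamma\circ\pi_\alpha$, where the function $b$ is close to $\frac12$. Let $z^*$ be the fixed point of $\pi_\alpha$, and put $\nu=b(z^*)$. Then $h=\prod_{i\geq0}(b\circ\pi_\alpha^i/\nu)$ is an eigenvector with eigenvalue $\nu$. On the invariant complement $\{\gamma(z^*)=0\}$, the derivative has norm at most $1/10$, by the Schwarz lemma.

Put $\gamma_k=F_\alpha^k\gamma-\gamma_\alpha$. Then $\|\gamma_k\|=O(0.55^k)$, so $\gamma_k$ obeys the linearized recursion up to errors $O(0.31^k)$. Summing these errors in the two invariant subspaces gives the claim, with $\phi(\gamma)=\lim\nu^{-k}\gamma_k(z^*)$. To obtain the stated normalization, multiply $\phi$ and divide $h$ by $\phi_0'(w_K)$.

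(b) Now let $z^*$ be the fixed point of $\pi_\beta$. The map $q_\beta(z^*,\cdot)$ is close to $2w$, so its inverse contracts $\{|w|<R_1\}$ into itself. Let $\mu$ be the multiplier of $q_\beta(z^*,\cdot)$ at its fixed point. Let $\chi_0$ be the Koenigs coordinate with derivative $1$ there, and put $\chi(\gamma)=\chi_0(\gamma(z^*))$. Images under $F_\beta$ are almost constant, which gives the bound on the norms. If two curves agree at $z^*$, then so do their images, and their distance shrinks by the factor $1/10$. Hence
\[
\psi(y)=\lim_{l\to\infty}F_\beta^l\bigl(\chi_0^{-1}(\mu^{-l}y)\bigr)
\]
exists and satisfies the estimate.

All these limits converge uniformly over systems, which gives the last assertions.
\end{proof}

The function $G_s=\chi\circ F_s\circ\psi$ is close to $A_s$ on a fixed small disc about $b_s$. Let $\hat b_s$ be its zero there, and put
\[
\hat v_s=1/G_s'(\hat b_s),\qquad\hat a_t=\phi(F_t\gamma_\alpha),\qquad
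\hat u_t=D(\phi\circ F_t)(\gamma_\alpha)h .
\]

A \emph{transition of type $e$} is a holomorphic map $T:\cK\to\cH$ that is uniformly within $\delta_1$ of $\gamma\mapsto T^0(\gamma(z_\omega))$, for some symbol $\omega$ and some model transition $T^0$ of type $e$. For example, $F_e$ is one for each top symbol $e$. Define
\[
\ep(T)=\chi(T\gamma_\alpha),\qquad\Phi(T)=\nu^MD(\chi\circ T)(\gamma_\alpha)h,\qquad
S_{T,n}(y)=\mu^n\ep(T)+x^n\Phi(T)y,
\]
where $x=\mu\nu=e^\eta$. If $e$ has level $i$, then $\ep(T)=O(\delta_1)$ and $\Phi(T)=e^{-\theta_i}\Phi_e+O(\delta_1)$. By Lemma \ref{lem:linear}(a) and Cauchy's estimates, for all $\gamma\in\cK$ and all $k$ beyond a fixed constant,
\begin{equation}\label{eq:expansion}
\chi(TF_\alpha^{M+k}\gamma)=\ep(T)+\Phi(T)\nu^k\phi(\gamma)+O(3^{-k}).
\end{equation}
In particular, for $k$ in a bounded range and $n$ large,
\begin{equation}\label{eq:renorm}
\mu^n\chi(TF_\alpha^{M+n+k}\gamma)=S_{T,n}(\nu^k\phi(\gamma))+O((3/4)^n).
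\end{equation}

\begin{lem}\label{lem:child}
Let $T$ be a transition of type $e$. Suppose $n$ is large and the coefficients of $S=S_{T,n}$ are within $O(\delta)$ of those of $S_e$. Then for each incidence $\iota=(e,t,k,s,l)$, the map
\[
T_\iota=F_s\circ F_\beta^{n+l}\circ T\circ F_\alpha^{M+n+k}\circ F_t
\]
is a transition of type $e(\iota)$. With $y_\iota=\mu^lS(\nu^k\hat a_t)$, we have
\begin{align*}
\ep(T_\iota)&=G_s(y_\iota)+O((3/4)^n),\\
\Phi(T_\iota)&=\nu^{M+k}\mu^lS'\,G_s'(y_\iota)\,\hat u_t+O((3/4)^n).
\end{align*}
\end{lem}

\begin{proof}
By \eqref{eq:renorm} and Lemma \ref{lem:linear}(b), uniformly on $\cK$,
\[
T_\iota\gamma=F_s\psi\bigl(\mu^lS(\nu^k\phi(F_t\gamma))\bigr)+O((3/4)^n).
\]
Since $\delta$ and $\delta_2$ are small in terms of $\delta_1$, this is within $\delta_1$ of the model transition of $\iota$ evaluated at $\gamma(z_t)$. Apply $\chi$ near $\gamma_\alpha$, and use Cauchy's estimate for the derivative.
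\end{proof}

The \emph{invariants} of a system are $\nu$, $\mu$, all $\hat a_t,\hat u_t,\hat b_s,\hat v_s$, and the numbers $\ep(F_e),\Phi(F_e)$ for the top symbols. For the model they equal
\[
\tfrac12,\quad2,\quad a_t,\quad\sigma u_t,\quad b_s,\quad2^{-M}\sigma e^{\theta(s)}v_s,\quad0,\quad e^{-\theta_2}\Phi_e .
\]

\subsection{The skew products}\label{sec:realize}

Let $\lambda$ be a small parameter that varies the derivatives of $A_\alpha$ and $A_\beta$ at their fixed points, and the value and derivative of each $A_t$, $A_e$, $A_s$ at $w_K$, $w_K$, $b_s$, respectively. We obtain systems $(z_\omega,A^\lambda_\omega)$. The map from $\lambda$ to the invariants has a block triangular derivative with invertible diagonal blocks. We restrict $\lambda$ to a small closed ball on which this map is biholomorphic.

Let $d$ be large. Let $p$ have $d$ simple roots: the points $z_\omega$, and further points within $1/d$ of $z_0$. Take its leading coefficient so large that $p$ has $d$ univalent inverse branches near $\overline\Delta$, each with image within $1/d$ of a root. Then all critical points of $p$ escape, and $J_p$ is a Cantor set coded by itineraries. Let $\pi_\omega$ be the branch at $z_\omega$, and give all other branches the extra symbol $0$.

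Put $A_0^\lambda=2R_2$ and $R=(R_1+R_2)/2$. Let $\ell_\omega$ be the Lagrange polynomials of the points $z_\omega$, including $z_0$, and define
\begin{equation}\label{eq:map}
f_\lambda=(p,q),\qquad q(z,w)=A(z,w)+(w/R)^d,\qquad A(z,w)=\sum_\omega\ell_\omega(z)A_\omega^\lambda(w).
\end{equation}
Since $A$ does not depend on $d$, we have $f_\lambda\in\sP_d$ for large $d$. Put $q_\omega(z,w)=q(\pi_\omega z,w)$. Then $f_\lambda$ maps the graph of $\gamma$ over $\pi_\omega(\Delta)$ onto the graph of $F_\omega\gamma$.

\begin{lem}\label{lem:realize}
For all sufficiently large $d$:
\begin{enumerate}
\item Each $f_\lambda$ defines a system. There is $\lambda_*$ whose invariants are those of the model, and the invariants are local coordinates near $\lambda_*$.
\item Every point of $J_p\times\{|w|\geq R_2\}$ has an unbounded orbit, which stays in this set.
\item Every critical value over $J_p$ either has $|w|>R_2$ or lies on one of the curves $c_\omega$.
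\end{enumerate}
\end{lem}

\begin{proof}
As $d\to\infty$, the family $(\pi_\omega,q_\omega)$ converges to $(z_\omega,A_\omega^\lambda)$, uniformly in $\lambda$. So the invariants converge as holomorphic functions of $\lambda$, and (1) follows from the inverse function theorem. For $z\in\Delta$ and $|w|\geq R_2$, the term $(w/R)^d$ dominates, so $|q|\geq2|w|$ and $\partial_wq\neq0$. This gives (2).

At a critical point we therefore have $|w|<R_2$, and $(w/R)^d=-w\,\partial_wA/d=O(1/d)$. The critical value is thus $A^\lambda_\omega(w)+O(1/d)$, where $\omega$ is the first symbol of $z$. This exceeds $R_2$ in modulus if $\omega=0$. It also does if $|w|\geq R_1$, by \eqref{eq:out} and $2R_1>R_2+1$. In the remaining case $\omega$ is a key symbol, because the other $A_\omega$ are affine and non-constant.
\end{proof}

Fix such a $d$. Let $B\subset\sP_d$ be a small closed rational box with $f_{\lambda_*}$ in its interior. Every $f$ near $B$ has a base of the same kind and defines a system in the same way. Put $x(f)=\mu\nu$. Let $1+\tau(f)$ be the shape of the three points $\hat b_s$ of the free register that carries $\tau$.

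\section{Axiom A maps near the model}\label{sec:hyp}

\subsection{From Axiom A maps to integer solutions}

Call a curve \emph{trapped} if it takes a value in $E$ and its oscillation is less than $r/(4\Lambda)$. Call a curve \emph{admissible} if it is obtained from $c_\alpha$ by applying key symbols, then one top symbol, and then lock symbols, with all curves along the way of norm less than $R_1$.

\begin{lem}\label{lem:trap}
If $f$ is near $B$ and is Axiom A or stable, then no admissible curve is trapped.
\end{lem}

\begin{proof}
A trapped curve lies within $r/(2\Lambda)$ of a point $w'$ of the net. The corresponding trap symbol maps it to a trapped curve, within $r$ of $w_*$. We can repeat this forever. So a trapped admissible curve yields a critical point $(z_0',w_0')$ over $J_p$ whose orbit $(z_k',w_k')$ stays in $|w|<R_1$. Its itinerary consists of key symbols, one top symbol $e$ at some time $k_0$, and then lock and trap symbols.

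Put $m_k=\partial_wq(z_k',w_k')$. Then $|m_k|\leq0.8$ for $k<k_0$, $|m_{k_0}|$ is bounded by a constant of the model, and $|m_k|\geq1.9$ for $k>k_0$. The point $w'_{k_0+1}$ has a bounded orbit with unbounded vertical derivative, so it lies in its fiber Julia set. Hence so does the critical point, and $f$ is not Axiom A.

Suppose that $f$ is stable, and replace $q$ by $q+\epsilon\ell_e(z)$ for small $\epsilon$. The critical points do not move. The integral in Theorem \ref{thm:J}(3) is harmonic in $\epsilon$. Its integrand is subharmonic in $\epsilon$ and jointly continuous, and $m_p$ has full support. So each term of the integrand is harmonic for each $z\in J_p$. The term $G(z_0',w_0')$ is non-negative and vanishes at $\epsilon=0$, so it vanishes identically. Thus the $w_n'$ are uniformly bounded for small $\epsilon$, and $\partial_\epsilon w_n'$ is bounded at $\epsilon=0$. On the other hand,
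\[
\frac{\partial_\epsilon w_n'}{m_{k_0+1}\cdots m_{n-1}}
=\ell_e(z_{k_0}')+\sum_{i<k_0}\ell_e(z_i')\,m_{i+1}\cdots m_{k_0}
+\sum_{k_0<i<n}\frac{\ell_e(z_i')}{m_{k_0+1}\cdots m_i}.
\]
For small $\delta_2$ the first term is close to $1$ and all other $\ell_e(z_i')$ are uniformly small. So the right side has modulus at least $\frac12$, and $\partial_\epsilon w_n'$ is unbounded. This is a contradiction.
\end{proof}

The next lemma says that a key fits in only one way.

\begin{lem}\label{lem:depth}
Let $T$ be a transition of type $e$. Suppose that no curve $F_\beta^lTF_\alpha^kc_\alpha$ is trapped, whenever it and its predecessors in $l$ have norm less than $R_1$. If $\eta\neq0$ is sufficiently small, there is an integer $n$ with
\[
\theta/2\leq n|\eta|\leq1/2\qquad\text{and}\qquad S_{T,n}=S_e+O(\delta).
\]
In particular, $\ep(T)$ is negligible.
\end{lem}

\begin{proof}
Put $\hat g=\phi(c_\alpha)$, which is as close to $g$ as we wish, and put
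\[
Y_{k,l}=\mu^l\chi(TF_\alpha^{M+k}c_\alpha).
\]
Suppose $l\geq1$ and $|Y_{k,l}|<R_0-\frac12$. Then $F_\beta^lTF_\alpha^{M+k}c_\alpha$ has oscillation less than $r/(4\Lambda)$ and is within $\delta$ of $Y_{k,l}$. It is not trapped, so
\begin{equation}\label{eq:window}
\dist(Y_{k,l},W)<\delta .
\end{equation}
Choose $n$ with $\frac23\leq|\mu^n\ep(T)/\ep_e|\leq\frac32$, and put $n=\infty$ if $\ep(T)=0$. Since $\ep(T)=O(\delta_1)$, we may assume that $n$ exceeds any constant fixed before $\delta_1$.

\emph{Step 1: the scales before $n$.} By \eqref{eq:expansion}, there is a constant $k_2$ such that
\[
|Y_{k,k}-x^k\Phi(T)\hat g|<r\qquad\text{for }k_2\leq k\leq n-k_2 .
\]
The points $x^k\Phi(T)\hat g$ start near the center of $C_e$ and move in steps of size $O(|\eta|)$. By \eqref{eq:window} and $\dist(C_e,Z)>3r$, they cannot cross $C_e$ in this range of $k$. As $\eta$ is small, it follows that
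\[
|x^k\Phi(T)/\Phi_e-1|\leq1/N\qquad\text{for }0\leq k\leq n .
\]
So $e^{k\eta}$ stays within $1/9$ of $1$ for all these $k$. Since $\eta\neq0$, the number $n$ is finite and $n|\eta|\leq\frac12$.

\emph{Step 2: the scale $n$.} Put $S=S_{T,n}$. By \eqref{eq:renorm}, for $|k|\leq N$,
\[
Y_{n-k,n}=S(2^kg)+O(\delta+(3/4)^n).
\]
By \eqref{eq:window}, Lemma \ref{lem:rigid} applies to $S$. Hence $Y_{n,n}$ and $Y_{n+1,n}$ lie within $2\vartheta$ of the guide points $S_e(g)$ and $S_e(g/2)$. Near these points $W$ consists of discs of radius $\delta$. Using \eqref{eq:window} again, we obtain $S=S_e+O(\delta+(3/4)^n)$.

\emph{Step 3: the lower bound.} Let $i$ be the level of $e$. Then
\[
e^{n\eta}=S'/\Phi(T)=e^{\theta_i}+O(\delta_1+(3/4)^n).
\]
The error is much smaller than $\theta$, so $n|\eta|\geq\theta/2$. Therefore $(3/4)^n$ and $\mu^{-n}$ are negligible, and the remaining claims follow.
\end{proof}

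\begin{prop}\label{prop:sound}
Let $j$ be a positive integer, and let $f\in B$ satisfy $x(f)=1$ and $\tau(f)=1/j$. If $f$ lies in $\overline{\sA_d}$ or in $\overline{\sS_d}$, then $j\in\Sigma$.
\end{prop}

\begin{proof}
Both loci are open and $x$ is a non-constant holomorphic function. So $f$ is a limit of maps with $\eta\neq0$ to which Lemma \ref{lem:trap} applies. We work along this sequence.

Apply Lemma \ref{lem:depth} to $F_e$ for each top symbol $e$, and let $\hat S_e=S_{F_e,n}$. Lemma \ref{lem:child} gives a transition $T_\iota$ for each incidence of $e$. Each $T_\iota$ is a composition of key symbols, one top symbol and lock symbols. So Lemma \ref{lem:trap} allows us to apply Lemma \ref{lem:depth} to it, and in the same way to its own children.

Since $\ep(T_\iota)$ is negligible, so is $G_s(y_\iota)$, and so is $y_\iota-\hat b_s$. Thus the configuration $(\nu,\mu,\hat a_t,\hat b_s,\hat S_e)$, which is close to the design, has negligible defects $o_\iota$.

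Consider the $i$-th counter. The marked incidences of $e_i^+$ and $e_i^-$ involve the same tooth $t$ and the same slot $s$. Their transitions $T^\pm$ have types $e^\pm$. Let $n^\pm$ be given by Lemma \ref{lem:depth}, and put $S^\pm=S_{T^\pm,n^\pm}$. By Lemma \ref{lem:child}, up to negligible errors,
\[
(S^\pm)'=x^{n^\pm}\nu^M\hat S'_{e_i^\pm}\hat u_t/\hat v_s .
\]
Now apply the previous paragraph to the children of $T^\pm$. Up to negligible errors, $S^+$ and $S^-$ send the two points $\hat a_t$ of the level $1$ key gadget to the two points $\hat b_s$ of the level $1$ lock gadget, in opposite orders. So $(S^+)'+(S^-)'$ is negligible. It follows that $o_i$ is negligible for $j_i=n^+-n^-$, and $|j_i\eta|\leq1$. Proposition \ref{prop:design}(a) gives $j\in\Sigma$.
\end{proof}

\subsection{From integer solutions to Axiom A maps}

\begin{prop}\label{prop:complete}
For every sufficiently large $j\in\Sigma$, some $f\in B$ with $x(f)=1$ and $\tau(f)=1/j$ lies in $\overline{\sA_d}$.
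\end{prop}

\begin{proof}
Fix an integer zero $(j_1,\dots,j_m)$ of $P$ with $j_1=j$, and let $\eta>0$ tend to $0$.

\emph{Step 1: choice of the invariants.} Put $\nu=\frac12$, $\mu=2e^\eta$, and
\[
n_0=\lfloor\theta_0/\eta\rfloor,\qquad n_i^-=\lfloor\theta_1/\eta\rfloor,\qquad
n_i^+=n_i^-+j_i,\qquad n_2=\lfloor\theta_2/\eta\rfloor .
\]
Then $n_2\geq9n_i^\pm$ and $n_i^\pm\geq9n_0$. Give all $\hat v_s$ their model values, and do the same for $\hat a_t$ and $\hat b_s$ in the two level $1$ gadgets. Define affine maps $\hat S_{e^\pm}=S_{e^\pm}+O(2^{-n_0})$ by requiring that
\[
\hat S_{e^\pm}(a_t)-b_s=\hat v_s\mu^{-n_0}\ep_*
\]
for both incidences of $e^\pm$.

Prescribe the following negligible defects:
\begin{align*}
o_\iota&=\hat v_s\mu^{-n_0}\ep_*&&\text{for an unmarked incidence},\\
o_\iota&=\hat v_s\mu^{-n_i^\pm}\hat S_{e^\pm}(0)&&\text{for the marked incidence of }e_i^\pm,\\
o_i&=x^{j_i}\bigl(1+\hat S'_{e^-}/\hat S'_{e^+}\bigr)&&\text{for }1\leq i\leq m .
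\end{align*}
Proposition \ref{prop:design}(b) provides the remaining $\hat a_t,\hat b_s$ and the maps $\hat S_e$ of level $2$. For the tooth $t$ and slot $s$ of the marked incidences of the $i$-th counter, choose $\hat u_t$ so that
\begin{equation}\label{eq:phase}
x^{n_i^\pm}\nu^M\hat S'_{e_i^\pm}\hat u_t/\hat v_s=\hat S'_{e^\pm}.
\end{equation}
The value of $o_i$ makes these two equations equivalent. Give the other $\hat u_t$ their model values. Finally, put $\ep(F_e)=\mu^{-n_2}\hat S_e(0)$ and $\Phi(F_e)=x^{-n_2}\hat S_e'$.

As $\eta\to0$, these invariants converge to a limit that depends only on $\mathbf c(1/j)$. This limit tends to the model values as $j\to\infty$. By Lemma \ref{lem:realize}(1), for large $j$ the invariants belong to maps $f_\lambda$ of the form \eqref{eq:map}. These converge to a map in $B$ with $x=1$ and $\tau=1/j$. It remains to show that $f_\lambda$ is Axiom A for small $\eta$.

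\emph{Step 2: a finite tree of transitions.} The roots are the maps $F_e$, with \emph{depth} $n_2$. By construction $S_{F_e,n_2}=\hat S_e$. Lemma \ref{lem:child} gives their children. We give $T_\iota$ the depth $n_i^\pm$ if $\iota$ is the marked incidence of $e_i^\pm$, and the depth $n_0$ otherwise. We have
\[
\ep(T_\iota)=o_\iota/\hat v_s+O(|o_\iota|^2)+O((3/4)^{n_2}),
\]
and $|\mu|(3/4)^9<\frac12$. In the marked case this and \eqref{eq:phase} give
\[
S_{T_\iota,n_i^\pm}=\hat S_{e^\pm}+O(2^{-n_i^\pm}).
\]
So Lemma \ref{lem:child} applies again, and we give the resulting grandchildren the depth $n_0$. Every transition $T$ of depth $n_0$ in the tree then satisfies $\mu^{n_0}\ep(T)\to\ep_*$. By Lemma \ref{lem:child} and \eqref{eq:child}, $x^{n_0}\Phi(T)$ is close to the slope of its type.

In summary, if $T$ is in the tree and has type $e$ and depth $n$, then $S_{T,n}$ is as close to $S_e$ as we wish, for $j$ large and then $\eta$ small. Also $n\eta\leq\theta_2$.

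\emph{Step 3: following the postcritical curves.} Let $\cC\subset\cK$ consist of the curves $c_\omega$ and their images under all words in key symbols. Each element of $\cC$ can be written as $F_\alpha^{M+k}\gamma$ with $k\geq-M$, where either $\gamma=c_\omega$, or $\gamma=F_t\gamma'$ with $\gamma'\in\cC$. Give it the label $a=g$ in the first case and $a=a_t$ in the second. Then $\phi(\gamma)=a(1+O(\sigma))$, with a constant depending only on the design and $g$. Call a curve \emph{out} if its modulus exceeds $R_2$ everywhere.

Let $T$ be in the tree, with type $e$ and depth $n$. For $l\geq0$ put
\[
\Gamma_l=F_\beta^lTF_\alpha^{M+k}\gamma,\qquad\zeta_l=2^{l-n}S_e(2^{n-k}a)\in Z .
\]
We claim that $\Gamma_l$ is out for some $l\leq n+O(1)$, and that before the first such $l$,
\begin{equation}\label{eq:track}
|\zeta_l|<R_1-1\qquad\text{and}\qquad\|\Gamma_l-\zeta_l\|<r/2 .
\end{equation}

Put $S=S_{T,n}$. If $k$ is at least a large constant $k_3$, then $\Gamma_0$ and $\zeta_0$ are small, and \eqref{eq:expansion} gives
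\[
\mu^l\chi(\Gamma_0)=x^{l-n}2^{l-n}\Bigl(S(0)+S'2^{n-k}\phi(\gamma)\bigl(1+O((2/3)^k)\bigr)\Bigr).
\]
For $l\leq n+O(1)$ we have $x^{l-n}=1+O(\theta)$. So by \eqref{eq:lower}, the right side is $\zeta_l(1+\epsilon)$ with $|\epsilon|\leq5r'$. As long as $\|\Gamma_l\|<R_1$, this curve is almost the constant $\mu^l\chi(\Gamma_0)$, and so it is within $r/2$ of $\zeta_l$.

If $k<k_3$, then $\zeta_0=2^{-k}\Phi_ea+o(1)$. By \eqref{eq:T0}, either $\Gamma_0$ is out, or it is within $5r'|\zeta_0|$ of $\zeta_0$ and $|\zeta_0|<3R_2$. Only boundedly many doublings remain before $|\zeta_l|>R_2$. Since $k_3$ is fixed before $\delta_1$ and $\delta_2$, the curve $\Gamma_l$ again stays within $r/2$ of $\zeta_l$.

In both cases, $|\zeta_l|$ never lies in $[R_1-1,R_2+1]$. When it first exceeds $R_2+1$, the curve $\Gamma_l$ is within $2r$ of $\zeta_l$ and hence is out. By \eqref{eq:lower} this happens for some $l\leq n+O(1)$. The claim follows.

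\emph{Step 4: the other symbols.} Let $\Gamma_l$ satisfy \eqref{eq:track}, and apply a symbol other than $\beta$. The symbol $0$ sends it out. By \eqref{eq:out}, so do the key and top symbols.

The trap symbols also send it out, because it is at distance at least $\delta/2$ from $E$. This is clear unless $\zeta_l$ is a guide point. In that case, comparing coefficients of $g$ and using Lemma \ref{lem:generic}(3) shows that $a=g$, $l=n$ and $k-n$ is bounded. Then \eqref{eq:renorm} and Step 2 place $\Gamma_l$ within $\delta/2$ of $\zeta_l$.

A slot symbol $s$ sends $\Gamma_l$ out unless $\zeta_l=b_s$. In that case $a=a_t$ for a tooth $t$, the tuple $\iota=(e,t,k-n,s,l-n)$ is an incidence, and $F_s\Gamma_l=T_\iota\gamma'$ with $\gamma'\in\cC$. We are back in Step 3, one level lower in the tree.

Finally, the symbol $0$ and all lock and trap symbols send the curves of $\cC$ out, by \eqref{eq:out} and $|w_K|>R_2/2+1$. The top symbols lead to Step 3. Since the tree is finite, there is $N_0$ with the following property. If $(z,w)$ lies on a curve of $\cC$, where $z\in J_p$ and the first symbol of $z$ is not a key symbol, then $(z,w)$ belongs to
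\[
\mathcal O=\{(z,w)\in J_p\times\C:|Q_z^{N_0}(w)|\geq R_2\}.
\]
By Lemma \ref{lem:realize}, the set $\mathcal O$ is closed, forward invariant and disjoint from $J_2$. Moreover, every postcritical point either lies in $\mathcal O$, or lies on a curve of $\cC$ and has a key symbol as its first symbol.

\emph{Step 5: the closure of the postcritical set.} Suppose that $(z,w)\in J_2$ lies in this closure. The same is true of its iterates, so the itinerary of $z$ consists of key symbols, and $w\in U$. Choose $(z',w')\to(z,w)$ with $w'\in J_{z'}\cap U$.

If the itinerary of $z'$ had only key symbols, then $U$ would lie in $K_{z'}$, contradicting $w'\in J_{z'}$. So there is a first time $i$ with another symbol, and $i\to\infty$ as $z'\to z$. Key symbols contract $U$, so $f_\lambda^i(z',w')$ is within $O(0.8^i)$ of $f_\lambda^i(z',c_\alpha(z'))$. The first point lies in $J_2$. The second lies in the compact set $\mathcal O\cap(J_p\times\overline U)$, which is disjoint from $J_2$. This is a contradiction, and $f_\lambda$ is Axiom A by Theorem \ref{thm:J}.
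\end{proof}

\section{Non-computability of the Axiom A locus}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
The equivalence follows from Propositions \ref{prop:sound} and \ref{prop:complete} and the inclusion $\sA_d\subset\sS_d$. It remains to check that $x$ and $\tau$ are computable on $B$.

The branches $\pi_\omega$, the two fixed points and the multipliers $\mu,\nu$ are computable from $f$, since they are obtained from simple roots of polynomials in fixed discs. The maps $\chi$ and $\psi$ are limits of computable maps, with a geometric rate that is uniform on $B$. So $G_s$ is computable, and so is its simple zero $\hat b_s$ in a fixed rational disc. The algorithm needs only finitely many rational constants. In particular, the numbers in the design need not be computable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Sigma$ be recursively enumerable but not recursive, and let $d$ be large enough for Theorem \ref{thm:universal}. Suppose that $\overline{\sA_d}\cap B$ is upper semi-computable. By Section \ref{sec:comp}, the set of $j$ such that
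\[
\overline{\sA_d}\cap\{f\in B:x(f)=1,\ \tau(f)=1/j\}=\emptyset
\]
is recursively enumerable. Up to finitely many elements, this set is the complement of $\Sigma$. So $\Sigma$ is recursive, a contradiction. The same argument applies to $\sS_d$.

In the normalized space of \cite{BW}, the polynomials $p$ and $q$ are monic, and the coefficients of $z^{d-1}$ in $p$ and of $zw^{d-1}$ in $q$ vanish. Each $f\in B$ is affinely conjugate to a normalized map. As $B$ is small, this map can be chosen to depend holomorphically and computably on $f$. It is a limit of normalized Axiom A maps if and only if $f\in\overline{\sA_d}$, and likewise for stable maps. So upper semi-computability in the normalized space would give the same contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:box}]
The open rational boxes that miss $\sA_d$ have the complement of $\overline{\sA_d}$ as their union. By Theorem \ref{thm:main} they cannot be enumerated, which gives the first claim.

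If a box meets $\sA_d$, a finite computation shows this, by the lower semi-computability proved in \cite{BW}. So if ZFC is consistent, every box that it proves to miss $\sA_d$ does miss $\sA_d$. The boxes with such a proof can be enumerated. Hence some box that misses $\sA_d$ is not among them.
\end{proof}

\subsection*{Future work}

The degree $d_0$ given by the proof is very large, and the quadratic case remains open. Our results concern the closures of $\sA_d$ and $\sS_d$. They do not decide whether the complements of these loci are computable, or whether Axiom A is decidable for a single map with rational coefficients. It would also be interesting to carry out the construction for all endomorphisms of $\mathbb P^2$, and for complex H\'enon maps, where tangencies would have to replace critical orbits.

\end{document}
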